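\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On the rate of convergence for a small light body in a two dimensional perfect fluid with bounded vorticity}
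\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a rate of convergence to the vortex-wave system for a shrinking rigid body with vanishing mass and nonzero circulation in a planar perfect fluid. The initial vorticity is any bounded, compactly supported function. It may touch the body, and it need not be flat or continuous there. For a body of size $\eps$, mass $m$ and bounded kinetic energy, the error on any bounded time interval is at most $(\eps+\sqrt m)^\kappa$ for some $\kappa>0$. For continuous vorticity every $\kappa<1$ is admissible, and we show that $\kappa=1$ is not. The convergence theorem of Glass, Lacave and Sueur \cite{GLS2} gave no rate and required the vorticity to vanish near the body.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider a rigid body of size $\eps$ moving freely in a perfect incompressible fluid of density one, and we ask how far its motion is from that of a point vortex. We identify $\R^2$ with $\C$, so that $x^\perp=ix$. Given a smooth, simply connected, compact set $\mathcal S_0$, the body and the fluid occupy
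\[
\mathcal S^\eps(t)=h^\eps(t)+e^{i\theta^\eps(t)}\eps\mathcal S_0
\quad\text{and}\quad
\mathcal F^\eps(t)=\R^2\setminus\mathcal S^\eps(t).
\]
With $n$ the normal pointing out of the fluid, the system is the following.

\medskip\noindent\textbf{Fluid equations:}
\begin{equation}\label{fluid}
\partial_tu^\eps+(u^\eps\cdot\nabla)u^\eps+\nabla\pi^\eps=0,\qquad \div u^\eps=0\qquad\text{in }\mathcal F^\eps(t).
\end{equation}
\textbf{Solid equations:}
\begin{equation}
m^\eps\ddot h^\eps=\int_{\partial\mathcal S^\eps(t)}\pi^\eps n\,ds,\qquad
\mathcal J^\eps\ddot\theta^\eps=\int_{\partial\mathcal S^\eps(t)}\pi^\eps(x-h^\eps)^\perp\cdot n\,ds.
\end{equation}
\textbf{Boundary conditions:} with $u_{\mathcal S}=\dot h^\eps+\dot\theta^\eps(x-h^\eps)^\perp$,
\begin{equation}\label{bc}
u^\eps\cdot n=u_{\mathcal S}\cdot n\ \text{ on }\partial\mathcal S^\eps(t),\qquad u^\eps\to0\ \text{ at infinity}.
\end{equation}

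Initially $h^\eps(0)=0$ and $\theta^\eps(0)=0$. The remaining data are as follows.

\medskip\noindent\textbf{Vorticity and circulation.} We fix $w_0\in L^\infty_c(\R^2)$ and $\gamma\neq0$. The initial velocity has curl $w_0$ in $\mathcal F^\eps(0)$ and circulation $\gamma$ around the body. We measure the discontinuity of $w_0$ by
\[
\mu_0:=\inf\{\|w_0-\phi\|_{L^\infty}:\ \phi\in C_c(\R^2)\}.
\]

\noindent\textbf{Mass and moment of inertia.} We assume only that $m^\eps,\mathcal J^\eps>0$ and $m^\eps\to0$. We set
\[
\lambda_\eps:=\eps+\sqrt{m^\eps}.
\]

\noindent\textbf{Initial solid velocity.} Let $\Phi(t,\cdot)$ be the harmonic function in $\mathcal F^\eps(t)$, vanishing at infinity, with $\partial_n\Phi=u_{\mathcal S}\cdot n$. We assume that the kinetic energy of the body, added mass included, is initially bounded:
\begin{equation}\label{E0}
\sup_\eps E^\eps(0)<\infty,\qquad
E^\eps:=m^\eps|\dot h^\eps|^2+\mathcal J^\eps|\dot\theta^\eps|^2+\int_{\mathcal F^\eps(t)}|\nabla\Phi|^2 .
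\end{equation}

For such data, \eqref{fluid}--\eqref{bc} has a unique global solution with log-Lipschitz velocity \cite[Theorem 1]{GLS}. The circulation is conserved, and the vorticity $w^\eps$ is transported by the measure preserving flow $X^\eps$ of $u^\eps$. We extend $u^\eps$ and $w^\eps$ by zero in the body, unless stated otherwise.

Let $K[w](x)=\frac{i}{2\pi}\int\frac{w(y)}{\bar x-\bar y}\,dy$ be the Biot--Savart operator of the plane. The limit is the vortex-wave system
\begin{equation}\label{VW}
\begin{gathered}
\partial_tw+\div(uw)=0,\qquad u=K[w]+\frac{\gamma}{2\pi}\frac{(x-h)^\perp}{|x-h|^2},\qquad \dot h=K[w](h),\\
w(0)=w_0,\qquad h(0)=0 .
\end{gathered}
\end{equation}
It has a global solution with $w\in L^\infty(\R^+;L^1\cap L^\infty)$ \cite{MP}. Every such solution is Lagrangian: $w$ is transported by the flow $X$ of $u$, which is a measure preserving homeomorphism from $\R^2\setminus\{0\}$ onto $\R^2\setminus\{h(t)\}$ \cite{LM}.

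\begin{Theorem}\label{MR}
There is a universal constant $C_0$ with the following property. Under the above assumptions, \eqref{VW} has only one solution. For every $T>0$, every ball $\mathcal B$ and every
\[
0<\kappa<\exp(-C_0\mu_0T),
\]
one has, for $\eps$ small enough,
\begin{equation}\label{rate}
\sup_{[0,T]}\Big(|h^\eps-h|+\|X^\eps-X\|_{L^1(\mathcal B\cap\mathcal F^\eps(0))}+\|u^\eps-u\|_{L^1(\mathcal B)}\Big)\leq\lambda_\eps^\kappa .
\end{equation}
In particular, if $w_0$ is continuous, \eqref{rate} holds for all $T>0$ and all $\kappa<1$. Moreover, uniformly on $[0,T]$, $w^\eps\to w$ strongly in $L^p$ for $p<\infty$ and $u^\eps\to u$ in $L^q_{loc}$ for $q<2$.
\end{Theorem}

For continuous vorticity this range of exponents is exact, even for a body of fixed density which starts at rest.

\begin{Theorem}\label{Sharp}
Let $\mathcal S_0$ be the unit disc centered at $1/2$, and let $\gamma=2\pi$, $m^\eps=\eps^2$, $\mathcal J^\eps=\eps^4/4$, $\dot h^\eps(0)=0$ and $\dot\theta^\eps(0)=0$. There is a radial $w_0\in C_c(\R^2)$ such that
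\[
\limsup_{\eps\to0}\ \lambda_\eps^{-1}|h^\eps(1)-h(1)|=+\infty .
\]
\end{Theorem}

\begin{Remark}
The term $\sqrt{m^\eps}$ is needed under \eqref{E0}. If $w_0=0$, a homogeneous disc of radius $\eps$ obeys $(m^\eps+\pi\eps^2)\ddot h^\eps=i\gamma\dot h^\eps$. If it does not spin and $E^\eps(0)=1$, it travels around a circle of radius $\sqrt{m^\eps+\pi\eps^2}/|\gamma|$, whereas $h\equiv0$.
\end{Remark}

Glass, Lacave and Sueur \cite{GLS2} proved the convergence to \eqref{VW} when $0\notin\supp w_0$, $m^\eps=\eps^\alpha m^1$, $\mathcal J^\eps=\eps^{\alpha+2}\mathcal J^1$ with $\alpha>0$, and the initial solid velocities do not depend on $\eps$. These data satisfy our assumptions, with $\lambda_\eps$ of order $\eps^{\min(1,\alpha/2)}$. Their proof is by compactness and gives no rate. The irrotational problem in a cavity is treated in \cite{GMS}. Several bodies are treated in \cite{GS}, again with a vorticity vanishing near the small ones. Vorticity touching the body is allowed in \cite{GLS}, but the limit mass is positive there and the convergence holds along a subsequence.

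A rate requires a stability estimate for \eqref{VW}, and the obstacle is the gradient $|x-h|^{-2}$ of the vortex field. Uniqueness was proved for vorticity constant near the vortex \cite{St,LM}, and recently by Meyer \cite{Me} when $|w_0(x)-w_0(0)|=O(|x|^\beta)$ with $\beta>2$. Meyer compares two flows in a weighted Lagrangian $L^2$ norm which treats radial and angular displacements differently, and he exploits the fast rotation of each particle. We use both ideas. He also suggests that the oscillation of the vorticity itself should give a further gain. We obtain such a gain from the shear between \emph{pairs} of particles, a Lagrangian form of the Orr mechanism. Theorem~\ref{Sharp} relies on the explicit solution of the linearized problem found by Smith and Rosenbluth \cite{SR}.

\begin{Remark}
Three points are left open. We do not know whether the exponent must deteriorate in time when $w_0$ is discontinuous. The rate $\eps^{\alpha/2}$ may not be optimal when $\alpha<2$ and the initial solid velocities are bounded. Finally, we do not extend the bound of $h^\eps$ in $W^{1,\infty}$ proved in \cite{GLS2} to vorticity touching the body; under \eqref{E0} alone it fails, by the previous remark.
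\end{Remark}

\section{Structure of the proof}

After a reflection and a rescaling of time, which preserve $\mu_0T$, we may assume that $\gamma=2\pi$. Both systems are reversible, so we consider all solutions on $I_T=[-1,T+1]$.

\medskip\noindent\textbf{First step. Approximate solutions.} The body enters the proof only through the following notion.

\begin{Definition}\label{Def}
Let $0<\ell<1$. An \emph{$\ell$-solution} consists of a Lipschitz curve $h$ with $|h(0)|\leq\ell$, and of Lipschitz curves $X_a$ with $X_a(0)=a$, indexed by labels $a\in\mathcal A\subset\C$, with the following properties on $I_T$.
\begin{enumerate}
\item[(a)] The map $a\mapsto X_a(t)$ is a measure preserving bijection from $\mathcal A$ onto a set whose complement, the \emph{hole}, lies in $B(h(t),\ell)$. We set $w(t,X_a(t))=w_0(a)$, and $w=0$ in the hole.
\item[(b)] $2\pi h+\int xw\,dx$ is constant, and $|\dot h-K[w](h)|\leq\ell$.
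\item[(c)] Let $Y_a=X_a-h$. Whenever $|Y_a|>\ell$,
\[
\dot X_a=i/\overline{Y_a}+K[w](X_a)+\overline{f(t,Y_a)} .
\]
Here $f(t,\cdot)$ is holomorphic in $\{|y|>\ell\}$ and, for some function $\mathfrak b(t)$,
\[
|f-\dot{\mathfrak b}\,y^{-2}|\leq\ell^2|y|^{-3}+\ell,\qquad|\mathfrak b|\leq\ell^3,\qquad|\dot{\mathfrak b}|\leq\ell .
\]
\end{enumerate}
\end{Definition}

An $\ell$-solution is an $\ell'$-solution for all $\ell'\in[\ell,1)$. A solution of \eqref{VW} is an $\ell$-solution for every $\ell$; the conservation law in (b) follows from the antisymmetry of the Biot--Savart kernel.

\begin{Proposition}\label{ProBody}
For small $\eps$ there is a curve $q^\eps$, with $|q^\eps-h^\eps|\leq C\lambda_\eps$ on $I_T$, such that $(q^\eps,X^\eps)$ is an $\ell$-solution with $\ell=C\lambda_\eps|\ln\lambda_\eps|$.
\end{Proposition}

\noindent\textbf{Second step. Averaged estimates.} At distance $r$ from $h$, particles rotate with angular velocity close to $r^{-2}$. The shear therefore amplifies radial errors by the factor $r^{-2}$. Proposition~\ref{ProAv} shows that averaging in time along trajectories gains exactly the factor $r^2$, both for the radial velocity and for the difference quotients of the velocity.

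\medskip\noindent\textbf{Third step. Stability.} We then compare two approximate solutions on successive time intervals of length of order $1/|\ln\ell|$, and we obtain the following.

\begin{Proposition}\label{ProStab}
There is a universal $C_0$ such that, for every ball $\mathcal B$, every $\kappa<\exp(-C_0\mu_0T)$ and all small $\ell$, any two $\ell$-solutions satisfy
\[
|\tilde h-h|+\int_{\mathcal B\cap\mathcal A\cap\tilde{\mathcal A}}|\tilde X_a-X_a|\,da\leq\ell^\kappa\qquad\text{on }[0,T].
\]
\end{Proposition}

\section{Basic material}

Fix $\mu>\mu_0$ and write $w_0=w^\sharp+w^\flat$, where $\|w^\sharp\|_\infty\leq\mu$ and $w^\flat\in C_c^\infty$ equals a constant $\omega_0$ near $0$. We enlarge $\mathcal B$ so that it contains both supports, and labels are taken in $\mathcal B$. The symbols $\lesssim$ and $\simeq$ involve universal constants only, while $C_*$ may depend on $w_0,w^\flat,\mu,\mathcal B,T$. We set $L=\ln(1/\ell)$. We always take $\ell$ so small that each constant $C_*$ met below is at most $\mu\sqrt L$.

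\subsection{Norms in time}

For a compact interval $J$, let $g^J$ be the mean of $g$ over $J$, and set
\begin{gather*}
\av g_J=\Big(\frac1{|J|}\int_J|g|^2\Big)^{1/2},\qquad
\|g\|_J=\sup_J|g|+|J|\av{\dot g}_J,\\
[g]_J=\sup\Big\{\Big|\int_Jfg\Big|:\ f\in H^1_0(J;\C),\ \|f\|_J\leq1\Big\}.
\end{gather*}
The norm $\|\cdot\|_J$ is submultiplicative and increases with $J$. We have
\begin{equation}\label{norms}
[g]_J\leq\int_J|g|,\quad [fg]_J\leq\|f\|_J[g]_J,\quad [\dot g]_J\leq\sup_J|g|,\quad \av{g-g^J}_J\leq2[\dot g]_J .
\end{equation}
For the last inequality, test against a primitive of $\overline{g-g^J}$. We write $3J$ and $J^*=9J$ for the concentric dilates of $J$.

\subsection{Logarithmic coordinates}\label{SecLog}

Consider an $\ell$-solution and let $r_a=|Y_a|$. The field $K[w]$ is bounded and log-Lipschitz, so $|\dot r_a|\leq C_*(r_a(1+|\ln r_a|)+\ell r_a^{-2})$ when $r_a>\ell$. Hence there is $r_0>0$ such that, on $I_T$ and for small $\ell$,
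\begin{equation}\label{radii}
r_a\leq C_*,\qquad r_a\geq4r_0\ \text{ if }w^\flat(a)\neq\omega_0,\qquad r_a\leq r_0\ \text{ if }|a|\leq2\ell .
\end{equation}
Let $\omega^\sharp$ and $\omega^\flat$ be the transports of $w^\sharp$ and $w^\flat$, extended in the hole by $0$ and $\omega_0$ respectively. Let $v^\sharp=K[\omega^\sharp]$ and $v^\flat=K[\omega^\flat]$. The function $\omega^\flat$ equals $\omega_0$ on $B(h,4r_0)$. Away from $h$ the velocity is log-Lipschitz, so $\omega^\flat$ is uniformly H\"older continuous and $|\nabla v^\flat|\leq C_*$. Also $|v^\sharp+v^\flat-K[w]|\leq C_*\ell$. Replacing $\ell$ by a fixed multiple of itself, we may assume that this last quantity is at most $\ell$.

Write $Y=e^Z$, $r=|Y|$ and $\Omega=r^{-2}$. Along trajectories we choose continuous determinations $Z_a=\sigma_a+i\theta_a$. Then (c) becomes
\begin{equation}\label{eqZ}
\dot Z_a=i\big(\Omega_a+\omega_0/2+\Omega_a\overline{V_a}\big),\qquad
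\dot\Omega_a=-2\Omega_a^2\Im V_a,\qquad V_a=V(t,Z_a),
\end{equation}
where $V=V^\sharp+V^\flat+V^e$ and
\begin{align*}
V^\sharp&=iY\,\overline{\big(v^\sharp(h+Y)-v^\sharp(h)\big)}=\frac1{2\pi}\int k(Z-Z_c)\,w^\sharp(c)\,dc,\qquad k(z)=\frac{e^{2z}}{e^z-1},\\
V^\flat&=iY\,\overline{\big(v^\flat(h+Y)-v^\flat(h)\big)}-\omega_0r^2/2 .
\end{align*}
We call $c$ a \emph{source}. The remainder $V^e$ is holomorphic for $r>\ell$, and
\begin{equation}\label{Ve}
|V^e-i\dot{\mathfrak b}e^{-Z}|\lesssim\ell^2r^{-2}+\ell r .
\end{equation}
Let $\chi$ be a smooth cutoff, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Since $\omega^\flat$ is constant near $h$,
\begin{equation}\label{Vflat}
V^\flat=\frac1{2\pi}\int k(Z-Z_c)\,\chi(r_c/r_0)\,w^\flat(c)\,dc\qquad\text{for }r\leq r_0 .
\end{equation}

For $0<\delta\leq\ell$ we put
\[
\Lambda(\delta,r)=\mu\ln(1/\delta)+\ell r^{-3}.
\]
We have $|v^\sharp(x)-v^\sharp(y)|\lesssim\mu|x-y|\ln(C_*/|x-y|)$ on bounded sets. With \eqref{Ve} and Cauchy's estimates, this gives, for points $Z,Z'$ with comparable radii $r\in[2\ell,C_*]$,
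\begin{equation}\label{pointwise}
|V(Z)|\lesssim\Lambda(\delta,r)r^2,\qquad
|V(Z)-V(Z')|\lesssim\Lambda(\delta,r)r^2\max(|Z-Z'|,\delta).
\end{equation}

Finally $k(z)=e^z+\frac12+\frac12\coth\frac z2$. Writing $z^n=z-2\pi in$, we get
\begin{equation}\label{partial}
\frac{k(\tilde z)-k(z)}{\tilde z-z}=\int_0^1e^{z_\vartheta}\,d\vartheta-\sum_{n\in\mathbb Z}\frac1{z^n\tilde z^n},\qquad z_\vartheta=(1-\vartheta)z+\vartheta\tilde z .
\end{equation}
We also fix an even smooth function $\chi_1$, supported in $[-4,4]$, whose $2\pi$-translates sum to $1$. Then $\Im k(z)=\sum_nk_0(z^n)$, where $k_0(z)=\chi_1(\Im z)\Im k(z)$ is odd in $\Im z$.

\subsection{Shear curves}

The relative position of two particles with comparable radii will be a curve of the following type.

\begin{Definition}
A Lipschitz curve $z=\sigma+i\varphi:J^*\to\C\setminus\{0\}$ with $|\sigma|\lesssim1$ is a \emph{shear curve} with parameters $(A,N)$ if there is a real function $p$, with $p\sigma\leq0$ and $|p|\simeq A|\sigma|$, such that
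\begin{equation}\label{shear}
\dot z=ip+g_0\sigma+g_1\varphi,\qquad\dot p=Ag_2\varphi+g_3p .
\end{equation}
Here $g_2$ and $g_3$ are real, $|g_j|\leq N$ for all $j$, and $[g_j]_I\leq N/A$ for $j=1,2,3$ and all intervals $I\subset J^*$. We set $D=\sup_{J^*}|z|$.
\end{Definition}

The next two lemmas are proved in the appendix. In both we assume that $N|J|\leq\eta_0$, a small universal constant.

\begin{Lemma}\label{LemShear}
A shear curve satisfies $\av p_{J^*}\lesssim D/|J|$. Moreover there is a universal $\eta>0$ such that the following holds.
\begin{enumerate}
\item[(i)] If $\inf_J|z|\geq\eta D$, then $\|1/z\|_J\lesssim1/D$.
\item[(ii)] Otherwise we say that $z$ is \emph{crossing}. Then $A|J|\geq1$, $\varphi$ has a first zero $t_0$ in $3J$, and $y=p(t_0)$ satisfies $|y|\simeq D/|J|$. Let
\[
z_0(t)=\sigma(t_0)+iy(t-t_0)=iy(t-\tau),\qquad z_1=z-z_0,
\]
so that $\Re\tau=t_0$ and $-\Im\tau\simeq1/A$. With $I_s=[t_0-s,t_0+s]$,
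\begin{align}
\av{\dot z_1}_{I_s}+\av{p-y}_{I_s}&\lesssim N|y|s&&(1/A\leq s\leq3|J|),\label{z1}\\
\Big|\int_{s\leq|t-t_0|\leq2|J|}\frac{z_1(t)}{(t-t_0)^3}\,dt\Big|&\lesssim N|y|&&(1/A\leq s\leq2|J|).\label{z1int}
\end{align}
\end{enumerate}
\end{Lemma}

Let $\mathsf M$ be the uncentered Hardy--Littlewood maximal operator. For $g\in H^1(J)$, extend $\dot g$ by zero and set
\[
g^*(x)=\sup_{s>0}\Big|\int\frac{\dot g(t)\,dt}{t-x+is}\Big|+\mathsf M\dot g(x),\qquad
\mathcal Mg=\|g\|_J+|J|(g^*+\mathsf Mg^*).
\]
The operator $\mathsf M$ and the maximal Cauchy integral are bounded on $L^2(\R)$ \cite{Stein}. Therefore
\begin{equation}\label{maximal}
\int_{3J}(\mathcal Mg)^2\lesssim|J|\,\|g\|_J^2 .
\end{equation}
For a shear curve $z$, we put $\mathcal M_zg=\mathcal Mg(t_0)$ if $z$ is crossing, and $\mathcal M_zg=\|g\|_J$ otherwise. Note that $\mathcal M_{-z}=\mathcal M_z$ and $\mathcal M_zg\geq\|g\|_J$.

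\begin{Lemma}\label{LemInt}
Let $z,\tilde z$ be shear curves with the same parameters, $f\in H^1_0(J)$ and $g\in H^1(J)$. Then
\begin{align}
\Big|\int_Jf\,k_0(z)\Big|&\lesssim\frac{|J|}{D^2}\,\mathcal M_zf,\label{int1}\\
\Big|\int_J\frac{fg}{z\tilde z}\Big|&\lesssim\frac{|J|}{D\tilde D}\big(\|g\|_J\,\mathcal M_zf+\|f\|_J\,\mathcal M_zg\big).\label{int2}
\end{align}
\end{Lemma}

The two curves can be exchanged in \eqref{int2}. We always use the one with the smaller $D$, so that $D\tilde D$ can be replaced by its $D^2$.

\section{First a priori estimates. Proof of Proposition~\ref{ProBody}}\label{SecBody}

In this section $\lambda=\lambda_\eps$, and the constants $C$ do not depend on $\eps$.

\subsection{Energy}

Let $\mathcal T$ map $\mathcal F^\eps(t)$ conformally onto $\{|x|>\eps\}$, fixing infinity. By scaling, $|\mathcal T'|$ is bounded above and below, and $|\mathcal T x|$ is comparable to $\eps+|x-h^\eps|$. We recall two facts from \cite[Sections 2 and 4]{GLS} and \cite[Theorem 4.1]{ILL}. First,
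\begin{equation}\label{decomp}
u^\eps=u_H+\nabla^\perp\ln|\mathcal T|+\nabla\Phi,\qquad
\|u_H\|_\infty\leq C\|w_0\|_{L^1}^{1/2}\|w_0\|_{L^\infty}^{1/2},
\end{equation}
where $u_H$ has curl $w^\eps$, is tangent to the boundary and has no circulation. Second, the quantity
\[
E^\eps-\frac1{2\pi}\iint\ln\frac{|\mathcal Tx-\mathcal Ty|\,|\mathcal Tx|}{|\mathcal Tx-\eps^2/\overline{\mathcal Ty}|}\,w^\eps(x)w^\eps(y)\,dx\,dy-2\int w^\eps\ln|\mathcal T|
\]
is conserved. Changing variables by $\mathcal T$, we deduce that
\begin{equation}\label{energy}
E^\eps(t)\leq C\ln(2+R)\qquad\text{if }\supp w^\eps(t)\subset B(h^\eps(t),R).
\end{equation}

\subsection{The guiding center}

Extend $u^\eps$ by $u_{\mathcal S}$ in the body. The extended field is divergence free, and its curl is $w^\eps+\Gamma$, where $\Gamma$ is a measure of mass $2\pi$ supported in $\mathcal S^\eps(t)$. Set
\[
z^\eps=\frac1{2\pi}\int x\,d\Gamma,\qquad
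\Pi=m^\eps h^\eps-\int_{\mathcal S^\eps(t)}x\,dx,\qquad
q^\eps=z^\eps+\frac{i}{2\pi}\dot\Pi .
\]
The classical conservation of the impulse reads
\begin{equation}\label{impulse}
2\pi q^\eps+\int xw^\eps\,dx=\text{constant}.
\end{equation}
To check it, fix a vector $e$ and let $\Psi=\nabla^\perp\big((1-\chi(|x|/R))\,x^\perp\cdot e\big)$ with $R$ large. The equations give
\[
\frac d{dt}\Big(\int_{\mathcal F^\eps}u^\eps\cdot\Psi+m^\eps\dot h^\eps\cdot e\Big)=\int_{\mathcal F^\eps}u^\eps\otimes u^\eps:\nabla\Psi=O(1/R).
\]
The bracket equals $e\cdot\big(\dot\Pi-\int x^\perp(w^\eps+\Gamma)\big)$, and \eqref{impulse} follows as $R\to\infty$.

\subsection{Conclusion}

Suppose that $E^\eps\leq E_*$ on some time interval around $0$, and let the constants depend on $E_*$ for the moment. Then $m^\eps|\dot h^\eps|\leq C\sqrt{m^\eps}$. The field equal to $\nabla\Phi$ in the fluid and to $u_{\mathcal S}$ in the body is divergence free. Testing it against the gradient of a linear function cut off at scale $\eps$ gives $|\int_{\mathcal S^\eps}u_{\mathcal S}|\leq C\eps$. Hence $|\dot\Pi|\leq C\lambda$.

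The function $g=\overline{u^\eps-K[w^\eps]}$ is holomorphic in the fluid, and $g=-i/(x-z^\eps)+O(|x|^{-3})$ at infinity. By \eqref{decomp} and interior estimates for $\nabla\Phi$, we have $|g|\leq C/\eps$ on a circle $|x-h^\eps|=C\eps$. By the maximum principle, $|g+i/(x-h^\eps)|\leq C\eps|x-h^\eps|^{-2}$ outside that circle. Thus $|z^\eps-h^\eps|\leq C\eps$ and $|q^\eps-h^\eps|\leq C\lambda$. In the same way, $f(t,y)=g(q^\eps+y)+i/y$ satisfies
\begin{equation}\label{fbody}
|f|\leq C\lambda|y|^{-2},\qquad\Big|f+\frac{\dot\Pi}{2\pi}y^{-2}\Big|\leq C\lambda^2|y|^{-3}\qquad\text{for }|y|\geq C\lambda .
\end{equation}
By \eqref{decomp}, the $L^1$ norm of $f$ on the fluid part of $\{|y|\leq C\lambda\}$ is at most $C\lambda$. We differentiate \eqref{impulse} and use $\int K[w^\eps]w^\eps=0$ to obtain
\[
|\dot q^\eps-K[w^\eps](q^\eps)|\leq\frac1{2\pi}\int|f(x-q^\eps)|\,|w^\eps|\,dx\leq C\lambda|\ln\lambda| .
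\]

For small $\eps$, the velocity of $q^\eps$ and that of the fluid at distance at least $1$ from $q^\eps$ are therefore bounded independently of $E_*$. So is the radius $R$ in \eqref{energy}. If $E_*$ is large enough, we get $E^\eps<E_*$, and by continuity all these estimates hold on $I_T$. It remains to set
\begin{equation}\label{bbody}
\mathfrak b=-\frac{\Pi-(m^\eps-\eps^2|\mathcal S_0|)q^\eps}{2\pi},\quad\text{so that}\quad
|\mathfrak b|\leq C\lambda^3,\quad\Big|\dot{\mathfrak b}+\frac{\dot\Pi}{2\pi}\Big|\leq C\lambda^2 .
\end{equation}
All the requirements of Definition~\ref{Def} are now met. \qed

\section{Averaged estimates}\label{SecAv}

For two labels of an $\ell$-solution, and any determinations of their angles, we write
\[
z_{ab}=Z_a-Z_b,\qquad W_{ab}=\frac{V_a-V_b}{z_{ab}} .
\]

\begin{Proposition}\label{ProAv}
There are universal constants $C_1,\eta_1>0$ such that the following holds for small $\ell$. Let $0<\delta\leq\ell$, and let $J\subset I_T$ satisfy $\dist(J,\partial I_T)\geq100|J|$. Let $a$ be a label whose radius $r$ at the midpoint of $J$ satisfies $r\geq100\ell$ and $\Lambda(\delta,r)|J|\leq\eta_1$. Then
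\begin{equation}\label{P}
[\Im V_a]_J\leq C_1\Lambda(\delta,r)r^4,\qquad[W_{ab}]_J\leq C_1\Lambda(\delta,r)r^4,
\end{equation}
for every $b$ such that $|\Re z_{ab}|\leq2$ and $|z_{ab}|\geq\delta$ on $J$.
\end{Proposition}

In the next two subsections $a,J,r,\delta$ are as in this statement and $r\geq e^{30}\ell$. We write $A=r^{-2}$ and $\Lambda=\Lambda(\delta,r)$. By \eqref{eqZ} and \eqref{pointwise}, a radius comparable to $r$ varies by a factor close to $1$ on $J^*$. A label $c$ is \emph{at scale $r$} if $|\ln(r_c/r)|\leq20$ on $J^*$. It is a \emph{neighbor} of $a$ if $|\sigma_a-\sigma_c|\leq5$ at the midpoint of $J$. Otherwise it is \emph{distant}, and then $|\sigma_a-\sigma_c|\geq4$ on $J^*$.

\subsection{Distant sources}

On $\{|\Re z|\geq2\}$, let $k_*$ denote either $k-\mathbf 1_{\Re z>0}$ or $k'$. Expanding in powers of $e^{\pm z}$, we see that $k_*$ has a periodic primitive $\mathcal K$ with
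\[
|\mathcal K|+|k_*|\lesssim\mathfrak m:=\min(e^{\Re z},e^{2\Re z}).
\]
Let $z(t)$ be a curve in this region and $p(t)\neq0$ a real function, with $|\dot z-ip|+|\dot p/p|\leq\nu(t)$ on the support of a cutoff $\psi(t)\geq0$. Then
\begin{equation}\label{IPP}
[\psi\,k_*(z)]_J\lesssim\int_J\frac{\mathfrak m}{|p|}\Big(\psi\big(|J|^{-1}+\nu\big)+|\dot\psi|\Big)dt .
\end{equation}
Indeed, $\psi k_*(z)$ is the time derivative of $\psi\mathcal K(z)/(ip)$, up to an error $O(\mathfrak m|p|^{-1}(\psi\nu+|\dot\psi|))$. We then use \eqref{norms}, and we bound the supremum of $\psi\mathfrak m/|p|$ by its mean plus its total variation.

\begin{Lemma}\label{LemFar}
Let $Z(t)$ be a convex combination of two trajectories, possibly from two different $\ell$-solutions, whose real parts stay within $2$ of $\sigma_a$ on $J$. If $c$ is distant, then
\begin{equation}\label{far}
[k_*(Z-Z_c)]_J\lesssim\int_J\min\Big(\frac r{r_c},\frac{r^2}{r_c^2}\Big)\Big(\frac{\min(r,r_c)^2}{|J|}+\mathbf 1_{r_c<r}\min\Big(1,\frac\ell{r_c}\Big)\Big)dt .
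\end{equation}
Moreover, for $j=0,1$,
\begin{align}
[\partial_Z^jV^\flat(Z)]_J&\leq C_*r^4\qquad\text{if }r\leq r_0/100,\label{farflat}\\
[\partial_Z^jV^e(Z)]_J&\lesssim\ell^3r^{-1}+|J|(\ell^2r^{-2}+\ell r).\label{fare}
\end{align}
\end{Lemma}

\begin{proof}
Let $p$ be the corresponding convex combination of the two $\Omega$'s, minus $\Omega_c$. Then $|p|\simeq\min(r,r_c)^{-2}$. By \eqref{eqZ} and \eqref{pointwise} we can take $\nu\lesssim\Lambda+\ell r_c^{-3}$ when $r_c\geq2\ell$. We apply \eqref{IPP} with $\psi=\chi(r_c/\ell)$, and we bound $(1-\psi)k_*$ in $L^1(J)$. This gives \eqref{far}. The choice $\psi=\chi(r_c/r_0)$ in \eqref{Vflat} gives \eqref{farflat}. Finally, an integration by parts yields $[\dot{\mathfrak b}e^{-Z}]_J\lesssim\ell^3r^{-1}(1+A|J|)$, and \eqref{fare} follows from \eqref{Ve}.
\end{proof}

\subsection{Neighbors}

\begin{Lemma}\label{LemNear}
Let $N\geq\Lambda$, with $N|J|$ below a small universal constant. Assume that, for all labels $b,c$ at scale $r$ and all intervals $I\subset J^*$,
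\begin{equation}\label{hyp}
\begin{gathered}
{}[\Im V_b]_I\leq Nr^4,\\
[W_{bc}]_I\leq Nr^4\quad\text{if }|\Re z_{bc}|\leq2\text{ and }|z_{bc}|\geq\delta\text{ on }J^* .
\end{gathered}
\end{equation}
Fix $b$ at scale $r$, and let $c$ range over the labels at scale $r$.
\begin{enumerate}
\item[(a)] The set $\mathcal N_b$ of the labels $c$ such that $\inf_{J^*}|z^n_{bc}|<\delta$ for some $n$ has measure $\lesssim\delta^2(1+r^2)$.
\item[(b)] For $c\notin\mathcal N_b$, each $z=z_{bc}^n$ is a shear curve with parameters $(A,CN)$, $C$ universal. Let $d\Theta_b=A^2|J|D^{-2}\,dc\,dn$, where $dn$ is the counting measure. Then, for all $g\in H^1(J)$,
\begin{equation}\label{count}
\int(\mathcal M_zg)^2\,d\Theta_b\lesssim\ln(1/\delta)\,\|g\|_J^2 .
\end{equation}
In particular $\Theta_b$ has mass $\lesssim\ln(1/\delta)$.
\item[(c)] One has $\av{\Omega_b-\Omega_b^J}_J\lesssim N$ and, for all $x\in\R$,
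\begin{equation}\label{count2}
A^2\int\frac{dc}{|\Omega_c^J-x|+|J|^{-1}}\lesssim\ln(1/\delta).
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) By \eqref{pointwise}, $|\dot z|\lesssim(A+\Lambda)\delta$ as long as $|z|\leq2\delta$. So each label of $\mathcal N_b$ satisfies $|z^n_{bc}|\leq2\delta$, for some $n$, during a time $\gtrsim\min(|J|,1/A)$. At a given time such labels have measure $\lesssim r^2\delta^2$. We conclude by Fubini's theorem.

(b) Write $z=\sigma+i\varphi$ and $p=\Omega_b-\Omega_c$. Then $-p/\sigma\simeq A$ and $\|\sigma/p\|_{J^*}\lesssim1/A$. Suppose first that $|\sigma|\leq2$ on $J^*$, and let $W=(V_b-V_c)/z$. By \eqref{eqZ}, the system \eqref{shear} holds with
\begin{align*}
g_0&=i\Omega_b\overline W+i(p/\sigma)\overline{V_c},&g_1&=\Omega_b\overline W,\\
g_2&=-2A^{-1}\Omega_b^2\Re W,&g_3&=-2\Omega_b^2(\sigma/p)\Im W-2(\Omega_b+\Omega_c)\Im V_c .
\end{align*}
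Otherwise $|\sigma|\geq1$ on $J^*$, and we take $g_1=g_2=0$, $g_0=(\dot z-ip)/\sigma$ and $g_3=\dot p/p$. In both cases the required bounds follow from \eqref{norms}, \eqref{pointwise} and \eqref{hyp}.

At a fixed time, the measure $A^2dc\,dn$ has bounded density in the variables $(\varphi,p)$, and $|p|\lesssim A$. Let $d\geq\delta$ and $y_d=\min(d/|J|,A)$. By Lemma~\ref{LemShear}, a curve with $D\leq d$ satisfies $|\varphi|\leq d$ and $|p|\lesssim y_d$ during half of $J^*$. Hence these curves have measure $\lesssim d\,y_d$.

Next let $I\subset3J$ be an interval with $|I|\leq1/A$. A crossing curve with $D\leq d$ and $t_0\in I$ satisfies $|p|\lesssim y_d$ and $|\varphi|\lesssim y_d|I|$ throughout $I$, since $|\dot z|\lesssim A|z|$. These curves have measure $\lesssim y_d^2|I|$. In other words, the crossing times have a density $\lesssim y_d^2$. By \eqref{maximal},
\[
A^2\int_{D\leq d}(\mathcal M_zg)^2\,dc\,dn\lesssim d\,y_d\,\|g\|_J^2 .
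\]
Summing over dyadic $d\geq\delta$ gives \eqref{count}, because $\sum_d\min(1,A|J|/d)\lesssim\ln(1/\delta)$.

(c) The first bound follows from \eqref{norms}, \eqref{eqZ} and \eqref{hyp}. If $d\geq|J|^{-1}$ and $|\Omega_c^J-x|\leq d$, then $|\Omega_c-x|\lesssim d$ during half of $J$. So these labels have measure $\lesssim A^{-2}\min(d,A)$, and we sum over dyadic $d$.
\end{proof}

We record two elementary bounds. If $\mathcal N$ is a set of labels at scale $r$, then at each time
\begin{equation}\label{small}
\int_{\mathcal N}|k(z_{bc})|\,dc\lesssim r|\mathcal N|^{1/2}.
\end{equation}
If $|\Re z|\lesssim1$ and $\av{\dot z-ix}_J\lesssim|J|^{-1}$ for a real constant $x$, then $\|e^{z-ixt}\|_J\lesssim1$, and therefore
\begin{equation}\label{expz}
[e^z]_J\lesssim(|x|+|J|^{-1})^{-1}.
\end{equation}

\subsection{Proof of Proposition~\ref{ProAv}}

If $|J|\leq r^2$, then \eqref{P} follows from \eqref{pointwise}. This covers all intervals of length at most $\ell^2$. Suppose that the proposition holds for all intervals of length at most $s$, and for all $\delta$ and all labels. Let $r^2<|J|\leq2s$. The condition $\Lambda|J|\leq\eta_1$ then forces $\ell/\eta_1\leq r\leq r_0/100$.

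Every interval $I\subset J^*$ is covered by a bounded number of overlapping subintervals of comparable length, to which the induction hypothesis applies with $\delta^4$ in place of $\delta$. By a partition of unity, \eqref{hyp} holds with $\delta^4$ and $N\lesssim C_1\Lambda$. If $C_1\eta_1$ is small, Lemma~\ref{LemNear} applies. Its conclusions involve only universal constants, since $N|J|\leq1$.

We now estimate $\Im V_a$ and $W_{ab}$. Wherever the field is holomorphic, its contribution to $W_{ab}$ is the mean of its derivative over the segment $[Z_b,Z_a]$.

\medskip\noindent$\bullet$ \emph{The fields $V^\flat$, $V^e$ and the distant sources.} By \eqref{farflat} and \eqref{fare}, the first two contribute $\lesssim\Lambda r^4$. We integrate \eqref{far} in $c$ and use the preservation of measure. The distant sources then contribute $\lesssim\mu L(r^4+|J|\ell r)\lesssim\Lambda r^4$. The real constant $\mathbf 1_{\Re z>0}$ plays no role.

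\medskip\noindent$\bullet$ \emph{Neighbors in $\mathcal N_a\cup\mathcal N_b$.} By \eqref{small} and $|z_{ab}|\geq\delta$, they contribute $\lesssim\mu r\delta^3\leq\mu r^4$.

\medskip\noindent$\bullet$ \emph{The other neighbors.} Let $f\in H^1_0(J)$ with $\|f\|_J\leq1$. By \eqref{int1} and \eqref{count}, their contribution to $\int f\Im V_a$ is
\[
\lesssim\mu r^4\int\mathcal M_zf\,d\Theta_a\lesssim\Lambda r^4 .
\]
For $W_{ab}$ we use \eqref{partial} with $z=z_{bc}$ and $\tilde z=z_{ac}$. By \eqref{int2} with $g=1$, the series contributes $\lesssim\mu r^4\int\mathcal M_zf\,(d\Theta_a+d\Theta_b)\lesssim\Lambda r^4$. For the exponential term, Lemma~\ref{LemNear}(c) allows us to apply \eqref{expz} with $x=(1-\vartheta)\Omega_b^J+\vartheta\Omega_a^J-\Omega_c^J$. Then \eqref{count2} gives the same bound.

\medskip
Thus \eqref{P} holds with a universal constant which does not depend on $C_1$. We choose $C_1$ larger than this constant, and then $\eta_1$ small. This closes the induction. \qed

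\section{Stability and passage to the limit}

\subsection{Comparison on a short time interval}

Consider two $\ell$-solutions, the second one being marked with a tilde. From now on $\Lambda=\mu L$ and $\varrho=\ell^{1/3}$. Note that $\Lambda(\ell^2,r)\simeq\Lambda$ for $r\gtrsim\varrho$. We set
\[
\xi_h=\tilde h-h,\qquad\xi_a=\tilde X_a-X_a,\qquad\zeta_a=\xi_a/Y_a,\qquad P_a=\tilde\Omega_a-\Omega_a,
\]
and, for an interval $J$,
\[
\rho_a(J)=\sup_J\max(r_a,\tilde r_a),\qquad d_a(J)=\min\big(1,\ \|\zeta_a\|_J+|J|\av{P_a}_J\big).
\]
If $a$ belongs to only one of $\mathcal A$ and $\tilde{\mathcal A}$, we keep the one available radius in $\rho_a$ and set $d_a=1$. Such labels lie in $B(0,2\ell)$. The distance between the two solutions is
\[
\mathcal E(J,\ell)=\Big(\int_{\rho_a(J)\geq\ell^{1/3}}\rho_a(J)^4\,d_a(J)^2\,da\Big)^{1/2},
\]
and it increases with $J$. We denote by $\mathsf H(J,\ell)$ the property
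\[
\mathcal E(J,\ell)\leq|J|\,\ell|\ln\ell|^2\qquad\text{and}\qquad\sup_J|\xi_h|\leq\ell|\ln\ell|^3 .
\]

\begin{Proposition}\label{ProStep}
There are universal constants $C_2\geq8$ and $\eta_2>0$ such that the following holds for every $M\geq4$ and all small $\ell$.
\begin{enumerate}
\item[(i)] $\mathsf H([0,\ell^3],\ell)$ holds.
\item[(ii)] Let $J,J'\subset[0,T+\frac12]$ satisfy
\[
|J\cap J'|\geq\max(|J|/M,|J'|/2),\qquad\sqrt M\,\Lambda|J|\leq\eta_2 .
\]
Then $\mathsf H(J',\ell/C_2)$ implies $\mathsf H(J,\ell)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\Xi=\sup_J|\xi_h|$. We may assume that $\Xi\leq\varrho/100$. In case (i) this is clear. In case (ii) we enlarge $I=J\cap J'$ continuously to $J$; as long as the bound holds, the proof below gives $\Xi\leq\ell L^3$, which is much smaller.

We write $\rho_a,d_a$ for $\rho_a(J),d_a(J)$, and $\mathsf E=\mathcal E(J,\ell)+\ell$. A label is \emph{good} if $\rho_a\geq\varrho$ and $d_a\leq1/10$, and \emph{bad} otherwise. It is \emph{tracked} if $\rho_a\geq\varrho$ and both $r_a$ and $\tilde r_a$ are at least $\rho_a/4$ on $J$. Radii of size $\gtrsim\varrho$ vary little on $J^*$, so good labels are tracked. Let $\hat\rho_a=\max(\rho_a,\varrho)$, and let $\hat d_a=d_a$ for good labels and $\hat d_a=1$ for bad ones. Since $\varrho^3=\ell$,
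\begin{equation}\label{basic}
\begin{gathered}
\|\hat\rho^2\hat d\|_{L^2}\lesssim\mathsf E,\qquad\int\hat\rho_a^{-2}\,da\lesssim L,\\
\sup_J|\xi_a|\lesssim\hat\rho_a\hat d_a,\qquad\int\hat\rho_a\hat d_a\,da\lesssim\sqrt L\,\mathsf E .
\end{gathered}
\end{equation}
For a function $G$ of the label, $\tn G$ is the $L^2$ norm of $\rho^2G$ over the tracked labels. Thus $\tn{\hat d}\lesssim\mathsf E$ and $\tn{\rho^{-3}}\lesssim\sqrt L$.

\medskip\noindent\textbf{1.} \emph{The smooth part and the centers.}
The difference $\tilde\omega^\flat-\omega^\flat$ vanishes on $B(h,3r_0)$. For a test function $\phi$, set $\phi_1=\phi\,\chi(|x-h|/r_0)$. By \eqref{radii},
\[
\int\phi\,(\tilde\omega^\flat-\omega^\flat)=\int_{\rho_a\geq r_0}w^\flat(a)\big(\phi_1(\tilde X_a)-\phi_1(X_a)\big)\,da .
\]
We use the classical inequality $|\phi_1(x)-\phi_1(y)|\lesssim|x-y|(\mathsf M\nabla\phi_1(x)+\mathsf M\nabla\phi_1(y))$, with the planar maximal function. It gives $\|\tilde\omega^\flat-\omega^\flat\|_{H^{-1}}\leq C_*\mathsf E$. Hence $v^\Delta=\tilde v^\flat-v^\flat$, which is harmonic on $B(h,3r_0)$, satisfies
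\begin{equation}\label{vDelta}
\|v^\Delta\|_{L^2(B(h,C_*))}+\sup_{B(h,r_0)}|v^\Delta|\leq C_*\mathsf E .
\end{equation}
We now use the conservation law of Definition~\ref{Def}(b). The holes and the initial centers contribute at most $C_*\ell$, and the smooth part at most $C_*\mathsf E$. By \eqref{basic},
\begin{equation}\label{Xi}
\Xi\lesssim\mu\int\hat\rho_a\hat d_a\,da+C_*\mathsf E\lesssim\mu\sqrt L\,\mathsf E .
\end{equation}
Consequently
\begin{equation}\label{admissible}
\tn{\Lambda\hat d+\rho^{-3}(\mu\sqrt L\,\mathsf E+\Xi+\ell)}\lesssim\Lambda\mathsf E .
\end{equation}

\noindent\textbf{2.} \emph{The equation for $\zeta$.} We claim that, for tracked labels,
\begin{equation}\label{claimzeta}
\av{\dot\zeta_a}_J\lesssim\av{P_a}_J+G_a\qquad\text{with}\quad\tn G\lesssim\Lambda\mathsf E .
\end{equation}
Let $U_a=\dot X_a-i/\overline{Y_a}$. A direct computation gives
\[
\dot\zeta_a=i(1+\zeta_a)P_a-i\tilde\Omega_a\frac{\xi_h}{Y_a}+\frac{\tilde U_a-U_a}{Y_a}-\zeta_a\frac{U_a-\dot h}{Y_a}.
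\]
The second and fourth terms are $O(\Xi\rho_a^{-3}+\Lambda\hat d_a)$. Moreover
\[
|\tilde U_a-U_a|\lesssim|\tilde v^\sharp(\tilde X_a)-v^\sharp(X_a)|+|v^\Delta(\tilde X_a)|+C_*|\xi_a|+\ell\rho_a^{-2}+\ell .
\]
By \eqref{vDelta} and \eqref{admissible}, only the first term on the right remains to be estimated.

Fix a time, and let $x_{ac}=X_a-X_c$ and $\tilde x_{ac}=\tilde X_a-\tilde X_c$. The sources with $\min(|x_{ac}|,|\tilde x_{ac}|)\leq\ell$, and those present in only one flow, have measure $\lesssim\ell^2$. They contribute $\lesssim\mu\ell$. The others contribute
\[
\lesssim\mu\int(|\xi_a|+|\xi_c|)\big(|x_{ac}|^{-2}+|\tilde x_{ac}|^{-2}\big)\,dc .
\]
The part containing $\xi_a$ is $\lesssim\Lambda|\xi_a|$. Distinguishing whether $r_c\geq r_a/2$ or not, we find $\int\hat\rho_c^{-2}|x_{ac}|^{-2}dc\lesssim L\rho_a^{-2}$. By the Cauchy--Schwarz inequality,
\[
\int\rho_a^2\Big(\int\frac{|\xi_c|}{|x_{ac}|^2}\,dc\Big)^2da\lesssim L\iint\frac{\hat\rho_c^2|\xi_c|^2}{|x_{ac}|^2}\,dc\,da\lesssim L^2\mathsf E^2,
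\]
and likewise with $\tilde x_{ac}$. Integrating in time proves \eqref{claimzeta}.

\medskip\noindent\textbf{3.} \emph{The equation for $P$.} We claim that
\begin{equation}\label{claimP}
\tn{[\dot P]_J}\lesssim\Lambda\mathsf E .
\end{equation}
By Proposition~\ref{ProAv}, Lemma~\ref{LemNear} applies to both flows at every scale $r\gtrsim\varrho$, with $\delta=\ell^2$ and $N\lesssim\Lambda$. If $a$ is tracked but bad, then \eqref{eqZ} and \eqref{P} give $[\dot P_a]_J\lesssim\Lambda=\Lambda\hat d_a$. If $a$ is good, then \eqref{eqZ} and \eqref{pointwise} give
\[
[\dot P_a]_J\lesssim\Lambda d_a+\rho_a^{-4}[\Im(\tilde V_a-V_a)]_J .
\]
We estimate the contributions to the last term. For a good label $c$ we choose the determinations so that
\[
\tilde Z_c=Z_c+\beta_c+j_c,\qquad\beta_c=\ln(1+\zeta_c),\qquad\|\beta_c\|_J\lesssim d_c,\qquad|j_c|\lesssim\Xi/\rho_c ,
\]
where $j_c=\ln\big((\tilde X_c-\tilde h)/(\tilde X_c-h)\big)$. For a bad label we set $\beta_c=1$. Thus $\|\beta_c\|_J\lesssim\hat d_c$ in all cases.

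\medskip\noindent$\bullet$ \emph{The remainders.} By \eqref{fare}, each of $V^e$ and $\tilde V^e$ contributes $\lesssim\ell\rho_a^{-3}$. So do the neighbors in $\mathcal N_a\cup\tilde{\mathcal N}_a$, by \eqref{small}. We discard these neighbors from now on.

\medskip\noindent$\bullet$ \emph{The smooth part.} The difference $V^\flat(\tilde Z_a)-V^\flat(Z_a)$ contributes at most $C_*(d_a+|J|\Xi\rho_a^{-3})$. To see this when $\rho_a\leq r_0/100$, write it as $\beta_a+j_a$ times the mean of $\partial_ZV^\flat$ over $[Z_a,\tilde Z_a]$. Then use \eqref{farflat} for $\beta_a$ and $|\partial_ZV^\flat|\leq C_*\rho_a^2$ for $j_a$. For larger $\rho_a$, use the Lipschitz bound on $v^\flat$. Next,
\[
|(\tilde V^\flat-V^\flat)(\tilde Z_a)|\lesssim\rho_a\big(|v^\Delta(\tilde X_a)|+|v^\Delta(\tilde h)|+C_*\Xi\big).
\]
By \eqref{vDelta} and \eqref{Xi}, this contributes at most $C_*|J|\sqrt L(\mathsf E+\Xi)\lesssim\Lambda\mathsf E$ in the norm $\tn\cdot$.

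\medskip\noindent$\bullet$ \emph{The terms containing $j$.} For a good source $c$, let $z=Z_a-Z_c$ and $\tilde z=\tilde Z_a-\tilde Z_c$. We classify $c$ as a neighbor or as distant according to the first flow, and we write
\[
k(\tilde z)-k(z)=\big((\beta_a-\beta_c)+(j_a-j_c)\big)\frac{k(\tilde z)-k(z)}{\tilde z-z}.
\]
The quotient is $O(\mathfrak m)$ for distant sources, and $O(1+\sum_n|z^n|^{-2}+\sum_n|\tilde z^n|^{-2})$ for neighbors. Hence the integral in $c$ of the modulus of the part containing $j$ is $\lesssim L\rho_a\Xi$. This part contributes $\lesssim\Lambda|J|\Xi\rho_a^{-3}\leq\Xi\rho_a^{-3}$.

\medskip\noindent$\bullet$ \emph{Distant sources.} If $c$ is good, the quotient equals $\int_0^1k'(z_\vartheta)d\vartheta$. By \eqref{IPP} with $\psi=1$ and $\nu\lesssim\Lambda$,
\[
\rho_a^{-4}\big[(\beta_a-\beta_c)k'(z_\vartheta)\big]_J\lesssim(d_a+d_c)\min\big(\rho_a^{-3}\rho_c,\ \rho_c^{-2}\big).
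\]
If $c$ is bad, we classify and treat it in each flow separately, using \eqref{far}. The first term of \eqref{far} gives $\rho_a^{-3}\hat\rho_c$. The second one gives $\Lambda|J|\ell\rho_a^{-3}$ after integration in $c$ against $\mu$. By \eqref{basic}, the distant sources contribute in total
\[
\lesssim\Lambda d_a+\rho_a^{-3}\big(\mu\sqrt L\,\mathsf E+\ell\big).
\]

\noindent$\bullet$ \emph{Neighbors.} If $c$ is good, we use \eqref{partial}. Since $\av{P_a}_J+\av{P_c}_J\leq|J|^{-1}$, the bound \eqref{expz} applies to $z_\vartheta$ with $x=\Omega_a^J-\Omega_c^J$. The exponential term thus contributes
\[
\lesssim\mu\rho_a^{-4}\int\frac{(d_a+d_c)\,dc}{|\Omega_a^J-\Omega_c^J|+|J|^{-1}} .
\]
By \eqref{count2} and Schur's test, this is $\lesssim\Lambda\mathsf E$ in the norm $\tn\cdot$.

For the series we apply \eqref{int2} with $g=\beta_a-\beta_c$. For bad neighbors we apply \eqref{int1} in each flow. We then use \eqref{count}, the Cauchy--Schwarz inequality and $\|\beta_c\|_J\leq\mathcal M_z\beta_c$. Uniformly in the test function, these terms contribute
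\[
\lesssim\Lambda d_a+\mu\sqrt L\,\Big(\int(\mathcal M_z\beta_c)^2\,(d\Theta_a+d\tilde\Theta_a)\Big)^{1/2},
\]
where each integral is over the neighbors treated in the corresponding flow. For these $\rho_a\lesssim\hat\rho_c$. We square the last term, multiply it by $\rho_a^4$, and integrate in $a$ with $c$ fixed. Applying \eqref{count} to $\Theta_c$ and $\tilde\Theta_c$, with $g=\beta_c$, we obtain the bound
\[
\mu^2L^2\int\hat\rho_c^4\|\beta_c\|_J^2\,dc\lesssim\Lambda^2\mathsf E^2 .
\]
Together with \eqref{admissible}, these estimates prove \eqref{claimP}.

\medskip\noindent\textbf{4.} \emph{Conclusion.}
In case (i), all labels with $\rho_a\geq\varrho$ are tracked. They satisfy $\zeta_a(0)=0$ and, by \eqref{eqZ} and \eqref{pointwise}, $|P_a|\lesssim\ell\rho_a^{-3}$ on $J$. Then \eqref{claimzeta} gives $\mathcal E(J,\ell)\lesssim|J|\Lambda(\mathcal E(J,\ell)+\ell)$. This and \eqref{Xi} imply $\mathsf H(J,\ell)$.

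In case (ii), let $\rho_a\geq\varrho$. Then $\rho_a(I)\geq\rho_a/2\geq(\ell/C_2)^{1/3}$. If $d_a(I)>1/10$, then $d_a\leq10\,d_a(I)$. Otherwise $a$ is tracked, and by \eqref{norms}
\[
\av{P_a}_J\lesssim\av{P_a}_I+\sqrt M\,[\dot P_a]_J,\qquad\|\zeta_a\|_J\leq\|\zeta_a\|_I+2|J|\av{\dot\zeta_a}_J .
\]
With \eqref{claimzeta} and \eqref{claimP} we get
\[
\frac{\mathcal E(J,\ell)}{|J|}\lesssim\frac{\mathcal E(I,\ell/C_2)}{|I|}+\sqrt M\,\Lambda\big(\mathcal E(J,\ell)+\ell\big).
\]
If $\eta_2$ is small, the term $\mathcal E(J,\ell)$ on the right is absorbed. By $\mathsf H(J',\ell/C_2)$, the rest is $\lesssim\ell(L+\ln C_2)^2/C_2+\sqrt M\mu L\ell$. For $C_2$ large and $\ell$ small we obtain $\mathcal E(J,\ell)\leq|J|\ell L^2$. Then \eqref{Xi} gives $\Xi\leq\ell L^3$.
\end{proof}

\subsection{Iteration. Proof of Proposition~\ref{ProStab}}

Let $\ell_k=C_2^k\ell$, $L_k=\ln(1/\ell_k)$ and $\tau_k=\eta_2/(2\mu L_k)$. Our two solutions are $\ell_k$-solutions as long as $\ell_k<1$. We construct intervals $J_k$ such that $\mathsf H(J_k,\ell_k)$ holds, starting from $J_0=[0,\ell^3]$.

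Fix a large $M$. We first multiply the length by $M$ at each step, keeping $0$ as left endpoint, as long as Proposition~\ref{ProStep} allows it. Then $O(\ln M)$ steps of ratio at most $4$ lead to $J_{k_0}=[0,\tau_{k_0}]$. Here $k_0\leq4L/\ln M$ for small $\ell$, so that
\[
L_{k_0}\geq L\,(1-4\ln C_2/\ln M).
\]
For $k\geq k_0$, let $J_{k+1}$ be the interval of length $\tau_{k+1}$ starting at the midpoint of $J_k$. Proposition~\ref{ProStep} applies with the value $4$ for $M$. The left endpoints $t_k$ satisfy
\[
\ln\frac{L_k}{L_{k+1}}\leq\frac{2\ln C_2}{L_k}=C_0\mu\,(t_{k+1}-t_k),\qquad C_0:=\frac{8\ln C_2}{\eta_2}.
\]
Hence $L_k\geq L_{k_0}e^{-C_0\mu t_k}$. In particular $\ell_k$ remains small until $[0,T]$ is covered.

By $\mathsf H(J_k,\ell_k)$ and \eqref{basic}, we have $|\xi_h|+\int|\xi_a|\,da\leq\ell_kL_k^4$ on $J_k$. It remains to choose $\mu$ close to $\mu_0$ and $M$ large. \qed

\subsection{Proof of Theorem~\ref{MR}}

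Two solutions of \eqref{VW} are $\ell$-solutions for every $\ell$, so they coincide by Proposition~\ref{ProStab}. We next apply that proposition to the solution of \eqref{VW} and to $(q^\eps,X^\eps)$, with an exponent slightly larger than $\kappa$ in order to absorb logarithms. By Proposition~\ref{ProBody}, this bounds the first two terms of \eqref{rate}.

By Section~\ref{SecBody}, the field $u^\eps-K[w^\eps]-i/(\bar x-\overline{q^\eps})$ has norm at most $C\lambda_\eps|\ln\lambda_\eps|$ in $L^1(\mathcal B)$. The third term of \eqref{rate} then follows from the first two and from
\[
\int_{\mathcal B}\Big|\frac1{x-y}-\frac1{x-y'}\Big|\,dx\leq C|y-y'|\big(1+|\ln|y-y'||\big).
\]
By \eqref{decomp}, $u^\eps$ is bounded in $L^q_{loc}$ for every $q<2$, and interpolation gives the convergence in these spaces. Finally, the convergence of the flows shows that $w^\eps\rightharpoonup w$ in $L^2$, uniformly in time. Since $\|w^\eps(t)\|_{L^2}\leq\|w(t)\|_{L^2}$ and $w\in C([0,T];L^2)$, the convergence is strong and uniform. It extends to all $p<\infty$ because the vorticities are uniformly bounded and have uniformly bounded supports. \qed

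\section{Failure of the linear rate. Proof of Theorem~\ref{Sharp}}

For a radial $w_0$, the solution of \eqref{VW} is $w=w_0$, $h=0$. Its angular velocity is $\omega(r)=r^{-2}(1+\int_0^rw_0(s)s\,ds)$. We also regard $\omega$ as a function of $\varsigma=r^{-2}$, so that $w_0=2\omega-2\varsigma\,\partial_\varsigma\omega$.

\begin{Lemma}\label{LemLin}
Take the body of Theorem~\ref{Sharp} and a radial $w_0\in C_c^\infty(\R^2\setminus\{0\})$. Then
\begin{equation}\label{SRformula}
\lim_{\eps\to0}\frac{2q^\eps(t)}{\eps}=1-it\int_0^\infty\big(e^{it\omega}-e^{it\varsigma}\big)\,d\varsigma .
\end{equation}
\end{Lemma}

\begin{proof}
The body is a disc at rest centered at $\eps/2$, and $u_H-K[w^\eps]$ is bounded. Hence $q^\eps(0)=\eps/2+O(\eps^2)$. We know that $q^\eps\to0$ and, as in \eqref{radii}, that $\supp w^\eps$ stays in a fixed annulus. Set $\varpi^\eps=(w^\eps-w_0)/\eps$. By \eqref{impulse},
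\[
2\pi\frac{q^\eps}\eps+\int x\varpi^\eps=\pi+O(\eps),\qquad
\partial_t\varpi^\eps+u^\eps\cdot\nabla\varpi^\eps=-\frac{u^\eps-u}{\eps}\cdot\nabla w_0 .
\]
By \eqref{fbody}, $|u^\eps-u|\leq C\eps(1+\|\varpi^\eps\|_\infty)$ on the annulus. So $\varpi^\eps$ is bounded, by Gronwall's lemma. By \eqref{fbody} and \eqref{bbody}, $f/\eps$ tends weakly to $0$ there. Along a subsequence, $\varpi^\eps\to\varpi$ weakly and $q^\eps/\eps\to q$, both uniformly in time. The limit satisfies $\varpi(0)=0$, $2\pi q+\int x\varpi=\pi$, and
\[
\partial_t\varpi+\omega\,\partial_\theta\varpi-\frac{w_0'}{r}\,\partial_\theta\psi=0,\qquad\psi=\Delta^{-1}\varpi-\frac{q\cdot x}{r^2}.
\]

Let $\varpi_1$ and $rg$ be the angular means of $\varpi e^{i\theta}$ and $\psi e^{i\theta}$, and let $Q=r^3\partial_rg$. Then $\partial_rQ=r^2\varpi_1$, with $Q=q$ for small $r$ and $Q=1/2$ for large $r$. The equation becomes $\partial_t\varpi_1=i\omega\varpi_1-iw_0'g$. Since $r^2w_0'=(r^3\omega')'$, integrating from infinity gives
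\[
\partial_tQ=i\omega Q+ir^3\omega'\int_r^\infty Q(t,s)\,\frac{ds}{s^3},\qquad Q(0,\cdot)=\frac12 .
\]
On each half-line $r\geq r_1>0$, this is a linear differential equation in $L^\infty$. As in \cite{SR}, one checks by substitution that its solution is
\[
2Q=e^{it\omega(r)}+it\,r^3\omega'(r)\int_r^\infty e^{it\omega(s)}\frac{ds}{s^3}.
\]
For small $r$ we have $\omega=r^{-2}$, and this formula reduces to \eqref{SRformula}.
\end{proof}

We now take
\[
\omega=\varsigma+\sum_{n\geq1}2^{-n}\chi_n(\varsigma)\frac{\sin\varsigma}{\varsigma}.
\]
Here $\chi_n$ is smooth, takes values in $[0,1]$, equals $1$ on $[2R_n,R_n^2]$, is supported in $[R_n,2R_n^2]$, and satisfies $|\chi_n'|\lesssim1/\varsigma$. We require $R_1\geq4$ and $R_{n+1}>2R_n^2$. The $n$-th term produces a smooth vorticity of size $O(2^{-n})$, supported in an annulus. Thus $w_0$ is continuous and compactly supported.

At $t=1$, the $n$-th term adds to the integral in \eqref{SRformula} the quantity
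\[
i2^{-n}\int\chi_n\,e^{i\varsigma}\frac{\sin\varsigma}{\varsigma}\,d\varsigma+O(1)=-2^{-n-1}\ln R_n+O(1).
\]
We choose $R_n$ and $\eps_n$ inductively. First we take $R_n$ so large that the $n$-th annulus lies in $B(0,\eps_{n-1}/2)$, and that the limit \eqref{SRformula} for the $n$-th partial sum has modulus larger than $2n$ at $t=1$. Then we take $\eps_n<\eps_{n-1}/2$ such that $|q^{\eps_n}(1)|\geq n\eps_n$ for this partial sum.

All the later annuli lie inside $\eps_n\mathcal S_0$. They do not affect the solution with $\eps=\eps_n$, so the same inequality holds for $w_0$. Since $|h^\eps-q^\eps|\leq C\eps$ and $\lambda_\eps=2\eps$, Theorem~\ref{Sharp} follows. \qed

\appendix

\section{Lemmas on shear curves}

\subsection{Proof of Lemma~\ref{LemShear}}

If $A|J|\leq1$, then $|\dot z|\lesssim|z|/|J|$ and all the claims follow, with case (i). Assume that $A|J|\geq1$.

Let $I\subset J^*$ be an interval of length $s\geq1/A$, and let $Q$ be the primitive of $Ag_2$ with zero mean on $I$. By \eqref{norms}, $\av Q_I\leq2N$. Since $|\dot Q|\leq NA$, we also have $|Q|\lesssim NAs$. Set
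\[
p_1=p-Q\varphi,\qquad\mathsf m=|\varphi|+s|p_1| .
\]
Then $|p|\leq(s^{-1}+|Q|)\mathsf m$, so $|z|\lesssim\mathsf m$. From \eqref{shear} we get $\dot p_1=g_3p-Q\dot\varphi$, and
\[
|\dot z-ip|\lesssim N\mathsf m,\qquad|\dot\varphi|\lesssim(s^{-1}+|Q|)\mathsf m,\qquad|\dot p_1|\lesssim(N+|Q|)(s^{-1}+|Q|)\mathsf m .
\]
We have $\int_I(N+|Q|)(s^{-1}+|Q|)\lesssim N$. By Gronwall's lemma, $\mathsf m$ is comparable to a constant $\mathsf m_I$ on $I$. Moreover, for every $t_1\in I$,
\begin{equation}\label{affine}
\av{p-p_1(t_1)}_I+\av{\dot z-ip_1(t_1)}_I\lesssim N\mathsf m_I .
\end{equation}

Take first $I=J^*$. By \eqref{affine}, $\varphi$ differs from $\varphi(t_1)+p_1(t_1)(t-t_1)$ by $O(\eta_0\mathsf m_I)$. Hence $D\simeq\mathsf m_I$ and $\av p_{J^*}+\av{\dot z}_{J^*}\lesssim D/|J|$, which also gives (i). If $|z(t_1)|<\eta D$ for some $t_1\in J$, then $|J||p_1(t_1)|\gtrsim D$, and $\varphi$ changes sign on $[t_1-|J|,t_1+|J|]$. At the zero $t_0$ we have $p_1(t_0)=y$ and $\mathsf m_I\simeq|I||y|$, for any of the above intervals $I$ containing $t_0$. This gives $|y|\simeq D/|J|$, and \eqref{affine} becomes \eqref{z1}.

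To prove \eqref{z1int}, translate time so that $t_0=0$. Let $\chi_0$ be an even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-\frac32,\frac32]$. Set
\[
\phi(t)=\chi_0\Big(\frac t{2|J|}\Big)-\chi_0\Big(\frac ts\Big),\qquad\psi(t)=\frac{\phi(t)}{2t}.
\]
By \eqref{z1}, the integral in \eqref{z1int} differs from $\int z_1\ddot\psi$ by $O(N|y|)$. Since $z_0$ is affine, \eqref{shear} gives
\[
\int z_1\ddot\psi=i\int\dot p\,\psi-\int(g_0\sigma+g_1\varphi)\dot\psi,
\]
where
\[
\dot p\,\psi=\frac y2Ag_2\phi+Ag_2\psi\Im z_1+yg_3\psi+(p-y)g_3\psi .
\]
The first term of $\dot p\,\psi$ has integral $O(N|y|)$, because $\phi$ is the difference of two bump functions. We split the other terms by a smooth dyadic partition into regions $|t|\simeq s'$, with $s\lesssim s'\lesssim|J|$. By \eqref{z1},
\[
\|z_1\|_{I_{s'}}\lesssim N|y|s'^2,\qquad\|\varphi\|_{I_{s'}}\lesssim|y|s',\qquad\av\sigma_{I_{s'}}\lesssim|y|/A .
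\]
Hence the terms containing $z_1$ and $p-y$ contribute $O(N^2|y|s')$, and the three others contribute $O(N|y|/(As'))$. Both bounds sum to $O(N|y|)$. \qed

\subsection{Proof of Lemma~\ref{LemInt}}

Functions of $H^1_0(J)$ are extended by zero. For a crossing curve, \eqref{z1} gives, on $I_{3|J|}$,
\begin{equation}\label{z1pt}
|z_1|\lesssim N|y||t-\tau|^2,\qquad|z|\simeq|z_0|=|y||t-\tau| .
\end{equation}

\noindent\textbf{1.} \emph{Proof of \eqref{int1}.}
The function $k_0$ is supported in $\{|\Im z|\leq4\}$. For $|\Re z|\lesssim1$ it satisfies $|k_0|\lesssim\min(|z|^{-1},|z|^{-2})$ and $|\nabla k_0|\lesssim|z|^{-2}$. This settles case (i). In case (ii), $k_0(z)-k_0(z_0)$ is $O(N/|y|)$ and is supported where $|t-t_0|\lesssim1/|y|$. Since $k_0(z_0)$ is odd about $t_0$,
\[
\Big|\int fk_0(z_0)\Big|\lesssim\int_{|t-t_0|\lesssim1/|y|}\frac{|f(t)-f(t_0)|}{|y||t-t_0|}\,dt\lesssim\frac{\mathsf M\dot f(t_0)}{y^2}.
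\]
We conclude with $|y|\simeq D/|J|$ and $N|J|\leq1$.

\medskip\noindent\textbf{2.} \emph{The regular part of $1/z$.}
Let $R_z=1/z$ in case (i), and $R_z=1/z-1/z_0=-z_1/(zz_0)$ in case (ii). Then $|R_z|\lesssim1/D$ on $J$. Let $F\in H^1_0(J)$, and let $\tilde z$ be crossing, with pole $\tilde\tau$ and crossing time $\tilde t_0$. We claim that
\begin{equation}\label{regular}
\Big|\int\frac{FR_z}{t-\tilde\tau}\,dt\Big|\lesssim\frac{\|F\|_J}{D}.
\end{equation}
By H\"older continuity, $|\int_IG/(t-\tilde\tau)|\lesssim\|G\|_I$ for every interval $I$ centered at $\tilde t_0$. This proves \eqref{regular} in case (i).

In case (ii), let $s=|\tilde t_0-t_0|+1/A$ and $I=[\tilde t_0-s/8,\tilde t_0+s/8]$. On $I$ we have $|t-\tau|\simeq s$, so \eqref{z1} and \eqref{z1pt} give $\|FR_z\|_I\lesssim\|F\|_JN/|y|$. This controls the integral over $I$. On $\{|t-t_0|\leq2s\}\setminus I$ we integrate the modulus. On the remaining set $\{2s\leq|t-t_0|\leq2|J|\}$,
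\[
\frac{FR_z}{t-\tilde\tau}=\frac{F(t_0)\,z_1(t)}{y^2(t-t_0)^3}
+O\bigg(\frac{N\|F\|_J}{|y||t-t_0|}\Big(\frac s{|t-t_0|}+\frac{|t-t_0|^{1/2}}{|J|^{1/2}}\Big)\bigg).
\]
By \eqref{z1int}, the integral is $O(\|F\|_JN/|y|)$. Since $N/|y|\lesssim1/D$, this proves \eqref{regular}.

\medskip\noindent\textbf{3.} \emph{Proof of \eqref{int2}.}
Take $F=fg$ and expand $1/(z\tilde z)$ into polar and regular parts. By Step 2, every product containing a regular part contributes $O(|J|\|F\|_J/(D\tilde D))$. If both curves are crossing, there remains
\[
\int\frac{F}{z_0\tilde z_0}\,dt=-\frac1{y\tilde y}\int_0^1\int\frac{\dot F(t)}{t-\tau_\vartheta}\,dt\,d\vartheta,\qquad\tau_\vartheta=(1-\vartheta)\tau+\vartheta\tilde\tau .
\]
Here it is essential that both poles lie in the lower half-plane. This is where we use the condition $p\sigma\leq0$, that is, the monotonicity of the rotation.

Let $x=\Re\tau_\vartheta\in3J$, and extend $g$ by constants. In $\dot F=\dot fg+f\dot g$ we replace the undifferentiated factors by their values at $x$. Since $|g(t)-g(x)|\leq\|g\|_J(|t-x|/|J|)^{1/2}$, and likewise for $f$, we get
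\[
\Big|\int\frac{\dot F(t)}{t-\tau_\vartheta}\,dt\Big|\lesssim\|g\|_J\,f^*(x)+\|f\|_J\,g^*(x).
\]
The mean of $f^*$ between $t_0$ and $\tilde t_0$ is at most $(f^*+\mathsf Mf^*)(t_0)$, and the same holds for $g^*$. This proves \eqref{int2}. \qed

\end{document}
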